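\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{thm*}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\esp}{\mathbb E}
\newcommand{\A}{{\mathcal A}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Sp}{{\mathcal S}}
\newcommand{\Lip}{{\mathcal L}}
\newcommand{\Hol}{{\mathcal H}^\alpha}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\cla}{\stackrel{{\cal D}}{\longrightarrow}}
\newcommand{\cqfd}{\hfill $\Box$\medskip}

\begin{document}

\title{\sc The Central Limit Theorem for Exponentially Mixing Actions of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
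We prove the central limit theorem and the weak invariance principle for H\"older observables of every exponentially mixing, volume preserving $C^{1+\alpha}$ action of $\Z^k$, $k\ge2$, on a compact manifold. Only correlations of two observables are assumed to decay. The general result known so far, due to Bj\"orklund and Gorodnik, requires exponential mixing of all orders. We make no assumption on the Lyapunov spectrum. The proof splits the ergodic sums into finitely many independent martingales attached to Lyapunov half-spaces. One ingredient is a superpolynomial large deviation bound for the Lyapunov exponents of such actions.
\end{abstract}

\section{Introduction and Main Results}

Let $M$ be a compact $d$-dimensional Riemannian manifold without boundary and let $\mu$ be its normalized volume. Let $(T^a)_{a\in\Z^k}$ be an action of $\Z^k$ by $C^{1+\alpha}$ diffeomorphisms preserving $\mu$, where $0<\alpha\le1$. By a \emph{weight} we mean a bounded, compactly supported, Riemann integrable function $h:\R^k\to\R$. For an observable $\varphi:M\to\R$ we consider the sums
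\[
S_N(\varphi,h)=N^{-k/2}\sum_{a\in\Z^k}h(a/N)\,\big(\varphi\circ T^a-\mu(\varphi)\big).
\]
The indicator function of $(0,1]^k$ gives the usual ergodic sums over cubes. Our aim is to show that these sums are asymptotically normal as soon as pair correlations decay exponentially.

Central limit theorems for smooth systems go back to Sinai (1960) and Leonov (1960), and Gordin (1969) introduced the martingale approximation by which many of them are proved. Martingale methods exist for $\Z^k$-actions endowed with a commuting filtration, see Voln\'y (2015), but a smooth action does not come with such a filtration. The results for smooth actions of rank $k\ge2$ have relied on correlations of high order instead. Levin (2013) and Cohen and Conze (2017) treated commuting toral endomorphisms by means of $S$-unit equations. Bj\"orklund and Gorodnik (2020) proved the CLT for all actions of groups of subexponential growth that are exponentially mixing of \emph{all} orders. This hypothesis was verified by Bj\"orklund, Einsiedler and Gorodnik (2020) for homogeneous actions of semisimple groups. For commuting automorphisms of nilmanifolds, Gorodnik and Spatzier (2015) obtained the orders two and three, and B\'enard and Varj\'u (2024) obtained all orders, again through Diophantine approximation.

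It is natural to ask whether mixing of some finite order is enough. For a single diffeomorphism this is Question~1.4 in Maldonado and O'Hare (2026). In that setting Dolgopyat, Kanigowski and Rodriguez Hertz (2024) showed that exponential mixing of a smooth measure implies the Bernoulli property. Maldonado and O'Hare obtain exponential mixing of all orders under an extra assumption on Pesin sets. They also report two recent results: Castro has deduced the CLT from exponential mixing for SRB measures of a single diffeomorphism, while Bassols Cornudella and Castro have shown that this implication fails for general invariant measures.

Here we answer the question for volume preserving actions of every rank $k\ge2$. This case does not reduce to the case of one map. The sum over one row of a cube of side $N$ has a H\"older norm that is exponentially large in $N$, so exponential mixing says nothing about the dependence between rows. Moreover, there is no single past. Each Lyapunov exponent defines its own filtration, and an observable may oscillate along some of these filtrations and not along others.

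We write $\Hol$ for the space of $\alpha$-H\"older functions on $M$ and $\|\cdot\|$ for its usual norm.

\begin{defi}
The action is exponentially mixing if there are $C>0$ and $0<\theta<1$ such that
\begin{equation}\label{em}
|\Cov(\varphi,\psi\circ T^a)|\le C\theta^{|a|}\|\varphi\|\,\|\psi\|
\qquad\mbox{for all }\varphi,\psi\in\Hol,\ a\in\Z^k.
\end{equation}
\end{defi}

By smoothing, this property does not depend on $\alpha$, and it follows from the same estimate for $C^r$ norms. Since $\alpha$ may be decreased, the next theorem covers all H\"older observables.

\begin{thm}\label{th:clt}
Let $k\ge2$ and assume that the action is exponentially mixing. Then, for every $\varphi\in\Hol$ and every weight $h$,
\[
S_N(\varphi,h)\cla {\mathcal N}\Big(0,\sigma^2(\varphi)\int h^2\Big),
\qquad\mbox{where }\ \sigma^2(\varphi)=\sum_{a\in\Z^k}\Cov(\varphi,\varphi\circ T^a).
\]
\end{thm}

Zero exponents, multiple exponents and resonances are allowed, and no element of the action has to be partially hyperbolic. The theorem applies to the dilates of any bounded Jordan measurable set. Unlike the theorem of Bj\"orklund and Gorodnik, it does not cover arbitrary F\o lner sequences.

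In Section~\ref{sec:clt} we derive Theorem~\ref{th:clt} from two estimates: a fourth moment bound, and a conditional independence property of averages over Bowen balls. The first is proved in Section~\ref{sec:mb}. The second is proved in Section~\ref{sec:bowen}, using the large deviation bound of Section~\ref{sec:ld}. The moment bound also gives the functional form of the result.

\begin{thm}\label{th:ip}
Under the assumptions of Theorem~\ref{th:clt}, the process $(S_N(\varphi,1_{(0,t]}))_{t\in[0,1]^k}$ converges in distribution in $D([0,1]^k)$ to $\sigma(\varphi)$ times a standard Brownian sheet.
\end{thm}

\section{A central limit theorem for weighted ergodic sums}\label{sec:clt}

For $a\in\R^k$ we put $T^a=T^{\lfloor a\rfloor}$. The letter $C$ stands for constants whose value may vary. By the multiplicative ergodic theorem for $\Z^k$-actions, see Kalinin and Katok (2001), there are linear forms $\chi_1,\dots,\chi_d$ on $\R^k$ such that $\chi_1(a),\dots,\chi_d(a)$ are the Lyapunov exponents of $T^a$ for every $a\in\Z^k$. We set
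\[
\Sigma=\{\chi_i/|\chi_i|:\chi_i\ne0\},\qquad
\lambda_i(a,\rho)=\chi_i(a)+\rho\quad\mbox{for }(a,\rho)\in\R^k\times\R .
\]
The supremum of a linear form $\chi$ on a set $D$ is denoted by $\chi[D]$.

A \emph{window} is a nonempty compact convex set $\Delta\subset\R^k\times(0,\infty)$. Its points record a time $a$ and a resolution $\rho$. We write $\Delta^\eta=\Delta+(0,\eta)$. Given a scale $R\ge1$, a window defines the Bowen metric
\[
d_\Delta(x,y)=\sup_{(a,\rho)\in R\Delta}e^{\rho}\,\dist(T^ax,T^ay).
\]
Let $\Lip_R(\Delta)$ be the set of functions $M\to[-1,1]$ that are $1$-Lipschitz for $d_\Delta$. Let $K_\Delta F(x)$ be the $\mu$-average of $F$ over the ball $\{y:d_\Delta(x,y)<1\}$. A quantity is \emph{negligible} if it is $O(R^{-p})$ for every $p$. The implied constants may depend on the windows, but not on the functions or points involved.

Besides (\ref{em}), this section uses the following two properties.

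\begin{enumerate}
\item For every $\varphi\in\Hol$ there is $C$ with the following property. If $B\subset\R^k$ is a rectangular box, in any orientation, with sides at least $1$, and if $|w_a|\le1$, then
\begin{equation}\label{mom}
\Big\|\sum_{a\in B\cap\Z^k}w_a\big(\varphi\circ T^a-\mu(\varphi)\big)\Big\|_4\le C|B|^{1/2}.
\end{equation}
\item \begin{enumerate}
\item Let $\Delta$ be a window and $\eta>0$. For measurable $F,G$ bounded by $1$, the difference $\langle K_\Delta F,G\rangle-\langle F,K_\Delta G\rangle$ is negligible, and so is the $L^1$-distance from $K_\Delta F$ to $\Lip_R(\Delta^\eta)$.
\item Let $\Delta_0,\Delta_1,\Delta_2$ be windows such that
\begin{equation}\label{adm}
\lambda_i[\Delta_0]>\min\big(\lambda_i[\Delta_1],\lambda_i[\Delta_2]\big),\qquad i=1,\dots,d.
\end{equation}
Then $\langle F-K_{\Delta_0}F,G\rangle$ is negligible for $F\in\Lip_R(\Delta_1)$ and $G\in\Lip_R(\Delta_2)$.
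\end{enumerate}
\end{enumerate}

Theorems~\ref{th:mom} and~\ref{th:bowen} below show that both follow from (\ref{em}).

\medskip

{\em Proof of Theorem~\ref{th:clt}.}

\paragraph*{The space of observables.}
Put $\|\psi\|_*^2=\sum_a|\Cov(\psi,\psi\circ T^a)|$. Then
\begin{equation}\label{var}
\Var\Big(\sum_aw_a\,\psi\circ T^a\Big)\le\|\psi\|_*^2\sum_aw_a^2 .
\end{equation}
Using the Cauchy--Schwarz inequality for $|a|\le C_pR$ and (\ref{em}) for the other terms, we get
\begin{equation}\label{log}
\|\psi\|_*\le C_p\big(R^{k/2}\|\psi\|_2+e^{-R}\big)\qquad\mbox{if }\|\psi\|\le e^{pR}.
\end{equation}
The H\"older norm thus enters only through its logarithm. As in the chaining argument of Dehling and Durieu (2011), this will allow us to sum corrections whose H\"older norms grow very fast.

Let $\V$ be the Hilbert space obtained from $\Hol$ and the nonnegative form
\[
(\varphi,\psi)=\sum_a\Cov(\varphi,\psi\circ T^a)
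\]
by dividing out null vectors and completing. Its norm is $\sigma(\cdot)$.

\paragraph*{The limit field.}
Fix a free ultrafilter on the positive integers. Limits in $N$ will be taken along it, and it is enough to identify the limit law of $S_N(\varphi,h)$ for each such ultrafilter. Let $(\Omega,\mathbb P)$ be the ultrapower of $(M,\mu)$, with the measure of Loeb (1975). We only use the following standard facts. A sequence $(F_N)$ bounded in $L^4(\mu)$ defines a random variable $[F_N]\in L^4(\mathbb P)$, and joint laws of such variables are the limits of the joint laws under $\mu$. In particular, scalar products pass to the limit.

For a nonempty compact convex $D\subset\R^k$ and $\rho>0$, let $\A(D,\rho)$ be the completed $\sigma$-algebra generated by the variables $[F_N]$ with $F_N\in\Lip_N(D\times\{\rho\})$. The multiples of these variables form an algebra containing the constants, so they are dense in $L^2(\A(D,\rho))$. Put
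\[
\A(D)=\bigcap_{\rho>0}\A(D,\rho).
\]
If $D$ is closed, convex and unbounded, let $\A(D)$ be generated by the $\A(D')$ with $D'\subset D$ compact and convex. We write $H_D=L^2(\A(D))$, and $E_D$ for the conditional expectation. A variable is \emph{local} if it belongs to $H_D$ for some compact $D$.

Let $W(\varphi,h)=[S_N(\varphi,h)]$, which is well defined by (\ref{mom}). Since the covariances are summable,
\begin{equation}\label{iso}
\langle W(\varphi,h),W(\psi,h')\rangle=(\varphi,\psi)\int hh'.
\end{equation}
So $W$ extends by continuity to $\V\times L^2(\R^k)$, with centered values. We abbreviate $W(\varphi,1_Q)$ to $W(\varphi,Q)$. Three further properties will be used.

First, $W(\varphi,h)\in H_D$ if $h$ vanishes outside $D$. Indeed, let $\varphi\in\Hol$, let $h$ be a weight and let $D$ be compact. Then $S_N(\varphi,h)$ is $\alpha$-H\"older for $d_{D\times\{\rho\}}$ with constant $O(N^{k/2}e^{-\alpha\rho N})$. Its truncation at level $c$ is therefore uniformly within $o(1)$ of $c\Lip_N(D\times\{\rho\})$.

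Second, for $z\in\R^k$ the maps $T^{Nz}$ induce a unitary operator $U_z$ with $U_zH_D=H_{D+z}$ and $U_zW(\varphi,h)=W(\varphi,h(\cdot-z))$.

Third, there is a constant $C_0$ such that, for closed balls of any radius $s>0$,
\begin{equation}\label{ind}
\A(B(z,s))\mbox{ and }\A(B(z',s))\mbox{ are independent if }|z-z'|\ge C_0s .
\end{equation}
This follows from (\ref{em}), because every element of $\Lip_N(B(z,s)\times\{s\})$ has the form $F\circ T^{Nz}$ with $\|F\|\le Ce^{CsN}$.

If $Y$ is local, (\ref{ind}) shows that $\langle Y,W(\psi,Q)\rangle$ has the same value for all bounded sets $Q$ that contain a certain ball. We define $\overline Y\in\V$ by
\[
(\overline Y,\psi)=\langle Y,W(\psi,Q)\rangle\qquad\mbox{for all }\psi\in\V\mbox{ and all such }Q.
\]
Note that $\overline{U_zY}=\overline Y$ and that $\overline{W(\varphi,Q)}=|Q|\varphi$ for bounded $Q$.

\paragraph*{Conditioning on half-spaces and cones.}

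\begin{lem}\label{markov}
Let $D_0,D_1$ be compact convex sets and let $D_2\supset D_0$ be closed and convex. Assume that $\chi[D_0]\ge\min(\chi[D_1],\chi[D_2])$ for all $\chi\in\Sigma$. Then $E_{D_2}Y=E_{D_0}Y$ for all $Y\in H_{D_1}$.
\end{lem}

{\em Proof.}
We may assume that $D_2$ is compact and that $|Y|\le1$. For $\rho>0$, approximating in $L^2(\A(D_1,\rho/2))$ and truncating, we find $F_N\in\Lip_N(D_1\times\{\rho\})$ with $\|Y-[F_N]\|_2\le\rho$. Apply Property~2 to the windows $D_0\times\{2\rho\}$, $D_1\times\{\rho\}$ and $D_2\times\{\rho\}$. It gives an $\A(D_0,3\rho)$-measurable $Y_\rho$ with $|Y_\rho|\le1$ and $[F_N]-Y_\rho\perp H_{D_2}$. A weak limit point $Y_0$ of $Y_\rho$, as $\rho\to0$, belongs to $H_{D_0}\subset H_{D_2}$ and satisfies $Y-Y_0\perp H_{D_2}$.
\cqfd

For $w\ne0$ put $\Sigma_w=\{\chi\in\Sigma:\chi(w)>0\}$. We call $I\subset\Sigma$ \emph{saturated} if it lies in some $\Sigma_w$ and contains every element of $\Sigma$ that is a nonnegative combination of elements of $I$. An element of $I$ is \emph{extreme} if it is not a nonnegative combination of the others. Removing extreme elements from a saturated set leaves a saturated set, and a pointed cone is generated by its extreme rays. Hence any two saturated sets $I\subset J$ are joined by a \emph{chain}, that is, a sequence of saturated sets in which one element is added at each step.

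For $I$ saturated and $p\in\R^k$, let $\Gamma(I,p)=\{a:\chi(a)\le\chi(p)\mbox{ for all }\chi\in I\}$. By the Farkas lemma, the elements of $\Sigma\setminus I$ are unbounded above on this cone. We put
\[
P^I_p=E_{\Gamma(I,p)},\qquad P^\chi_t=E_{\{\chi\le t\}}.
\]

\begin{lem}\label{cones}
\begin{enumerate}
\item[(i)] The operators $P^I_p$ and $P^\chi_t$ map local variables to local variables.
\item[(ii)] Let $\chi\notin I$, and let $I$ and $I\cup\{\chi\}$ be saturated. If $t\ge\chi(p)$, then $P^I_p$ and $P^\chi_t$ commute. If $t=\chi(p)$, their product is $P^{I\cup\{\chi\}}_p$.
\item[(iii)] If $w\ne0$ and $Y$ is local and centered, then $P^{\Sigma_w}_pY=0$ for some $p$.
\end{enumerate}
\end{lem}

{\em Proof.}
(i) Let $D_2$ be the cone or the half-space. On $D_2$ each linear form either attains its supremum or is unbounded. So for any compact $D_1$, the convex hull $D_0$ of finitely many suitable points of $D_2$ satisfies the assumption of Lemma~\ref{markov}.

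(ii) Let $D_2=\Gamma(I,p)$ and $D=D_2\cap\{\chi\le t\}$. Then $\xi[D]=\xi[D_2]$ for $\xi\in I$, and $\chi[D]=t$. The remaining elements of $\Sigma$ are unbounded above on $D$, because $D\supset\Gamma(I\cup\{\chi\},p)$. So for every compact convex $D_1\subset\{\chi\le t\}$, Lemma~\ref{markov} applies with some $D_0\subset D$. Hence $P^I_pP^\chi_t=E_D$, which is self-adjoint.

(iii) Let $Y\in H_{D_1}$, where $D_1$ is a ball centered at $0$. Put $p=-tw$ with $t>0$, $D_0=D_1+p$ and $D_2=\{a:\chi(a)\le\chi[D_0]\mbox{ for all }\chi\in\Sigma_w\}$. For $\chi\notin\Sigma_w$ we have $\chi[D_0]\ge\chi[D_1]$. Thus $E_{D_2}Y=E_{D_0}Y$, which vanishes for large $t$ by (\ref{ind}). Finally, $\Gamma(\Sigma_w,p)\subset D_2$.
\cqfd

\paragraph*{Martingale subspaces.}
For $\chi\in\Sigma$, let $\Sp_\chi$ be the closed subspace of those $\varphi\in\V$ for which $P^\chi_tW(\varphi,h)=0$ whenever $t\in\R$ and $h$ vanishes on $\{\chi\le t\}$. Equivalently,
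\begin{equation}\label{mart}
P^\chi_tW(\varphi,h)=W(\varphi,h1_{\{\chi\le t\}})\qquad\mbox{for all }t\mbox{ and }h.
\end{equation}
For $I\subset\Sigma$, let $\Sp_I$ be the closed span of the $\Sp_\chi$, $\chi\in I$. Let $\Pi_I$ be the orthogonal projection of $\V$ onto $\Sp_I^\perp$, and write $\Pi_\chi=\Pi_{\{\chi\}}$. The next proposition produces elements of these subspaces. It is the step that needs negligible errors in Property~2, rather than errors that merely tend to zero.

\begin{proposition}\label{pro1}
If $I$ is saturated, $Y$ is local and $P^I_pY=0$ for some $p$, then $\overline Y\in\Sp_I$.
\end{proposition}

{\em Proof.}
Take a chain $I_j=I_{j-1}\cup\{\xi_j\}$ from $\emptyset$ to $I$. By Lemma~\ref{cones},
\[
Y=\sum_j\big(1-P^{\xi_j}_{\xi_j(p)}\big)P^{I_{j-1}}_pY ,
\]
and all the terms are local. So it is enough to show that $\overline Y\in\Sp_\chi$ when $P^\chi_tY=0$.

Let $B$ be the closed unit ball. Fix a compact convex $D$ with $\chi[D]=-1$ and $\xi[D]\ge1$ for all $\xi\in\Sigma\setminus\{\chi\}$. Fix $q\ge3$ with $D\subset qB$. Let $0<\rho\le1$ satisfy $6\rho\le|\chi_i|$ whenever $\chi_i\ne0$, and put
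\[
\Delta_1=B\times\{\rho\},\qquad\Delta_0=D\times\{2\rho\},\qquad\Delta=D\times\{3\rho\}.
\]
If $\chi_i$ is not a positive multiple of $\chi$, then $\lambda_i[\Delta_0]>\lambda_i[\Delta_1]$. If it is, then $\lambda_i[\Delta_0]>-|\chi_i|>\lambda_i[q\Delta]$. So (\ref{adm}) holds with $\Delta_2=q\Delta$.

\smallskip
\emph{Step 1: successive corrections.}
Let $g\in c\Lip_R(\Delta_1)$, where $c$ is a constant. By Property~2(a), choose $g',g''\in c\Lip_R(\Delta)$ at negligible distance from $K_{\Delta_0}g$ and from $K_{\Delta_0}g'$ respectively. By Property~2 and Jensen's inequality, up to negligible errors,
\begin{equation}\label{corr}
\|g'\|_2^2=\langle g,g''\rangle,\qquad\|g''\|_2\le\|g'\|_2,\qquad
\langle g-g',G\rangle=0\quad\mbox{for all }G\in\Lip_{qR}(\Delta).
\end{equation}
Moreover $g-g'\in2c\Lip_{qR}(\Delta_1)$, so the construction can be repeated at scale $qR$. Put $R_j=q^jR$, $g_0=g$ and $g_{j+1}=g_j-g_j'$, where $g_j'$ is formed at scale $R_j$. The resulting factors $2^j\le R_j$ do not affect negligibility.

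Let $j\ge1$. The last relation of (\ref{corr}) at step $j-1$ and the first one at step $j$ show that $\|g'_j\|_2$ is negligible in terms of $R_j$. By (\ref{log}), so is $\|g_j'\|_*$. Hence $g_j$ converges in $\V$ to some $g_\infty$, and
\begin{equation}\label{close}
\sigma(g-g_\infty)\le CR^{k/2}\|g'\|_2+o(1)\qquad\mbox{as }R\to\infty,
\end{equation}
with $C$ independent of $\rho$ and $c$.

\smallskip
\emph{Step 2: $g_\infty\in\Sp_\chi$.}
Here $g$ and $R$ are fixed. Let $t'\in\R$, let $h$ be continuous with compact support in $\{\chi>t'\}$, and let $D'\subset\{\chi\le t'\}$ be compact and convex. The set $D''=D'-\conv({\rm supp}\,h)$ satisfies $\chi[D'']<0$. Choose $\rho'$ small and then $\ell$ large, so that (\ref{adm}) holds with $\Delta_2=[\ell,q\ell]\cdot(D''\times\{\rho'\})$.

Let $G_N\in\Lip_N(D'\times\{\rho'\})$. For large $N$ take $j=j(N)$ with $\ell\le N/R_j\le q\ell$. If $h(a/N)\ne0$, then $G_N\circ T^{-a}\in\Lip_{R_j}(\Delta_2)$. By Property~2(b) and the bound on $\|g_j'\|_2$, the numbers $\langle g_j\circ T^a,G_N\rangle$ and $\mu(g_j)$ are negligible. Thus $\langle S_N(g_{j(N)},h),G_N\rangle\to0$. By (\ref{var}), for every $i$,
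\[
|\langle W(g_i,h),[G_N]\rangle|\le C\sum_{j\ge i}\|g'_j\|_* .
\]
Letting $i\to\infty$ gives $W(g_\infty,h)\perp H_{D'}$, and the claim follows by density.

\smallskip
\emph{Step 3: conclusion.}
Take $s>0$ with $Y\in H_{sB}$ and $-s\le t$, so that $E_{sD}Y=0$. Let $\varepsilon>0$. By reverse martingale convergence we can choose $\rho$ so that $\|\esp(Y|\A(sD,3s\rho))\|_2\le\varepsilon$. Next choose $c$ and $f_N\in c\Lip_{sN}(\Delta_1)$ with $\|Y-[f_N]\|_2\le\varepsilon$, and apply Step~1 to $f_N$ with $R=sN$. By (\ref{corr}),
\[
\|[f_N']\|_2^2=\langle[f_N],[f_N'']\rangle\le2\varepsilon\|[f_N']\|_2 .
\]
By (\ref{close}) and Step~2, the limit of the distance in $\V$ from $N^{-k/2}f_N$ to $\Sp_\chi$ is at most $C\varepsilon$.

The vectors $N^{-k/2}f_N$ are bounded in $\V$ by (\ref{log}). By (\ref{em}), for a large ball $Q$ depending only on $s$,
\[
\lim_N\,(N^{-k/2}f_N,\psi)=\langle[f_N],W(\psi,Q)\rangle
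\]
for $\psi\in\Hol$, and hence for all $\psi\in\V$. If $\psi\perp\Sp_\chi$, we conclude that $|(\overline Y,\psi)|\le C\varepsilon\sigma(\psi)$, with $C$ independent of $\varepsilon$. Thus $\overline Y\in\Sp_\chi$.
\cqfd

\begin{lem}\label{proj}
\begin{enumerate}
\item[(i)] If $I\supset\Sigma_w$ for some $w\ne0$, then $\Pi_I=0$.
\item[(ii)] If $I$ and $I\cup\{\chi\}$ are saturated, then $\Pi_I\Pi_\chi=\Pi_\chi\Pi_I=\Pi_{I\cup\{\chi\}}$.
\end{enumerate}
\end{lem}

{\em Proof.}
(i) Apply Lemma~\ref{cones}(iii) and Proposition~\ref{pro1} to $Y=W(\varphi,[0,1]^k)$, for which $\overline Y=\varphi$.

(ii) We may assume $\chi\notin I$. Use orthonormal coordinates on $\R^k$ whose first coordinate is $\chi$, and let $Q=[0,1]^k$. Define $\Theta\varphi=\overline Y$, where $Y=(1-P^\chi_0)W(\varphi,Q)$. The linear map $\Theta$ takes values in $\Sp_\chi$ by Proposition~\ref{pro1}, and it is the identity on $\Sp_\chi$.

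We claim that $\Theta$ is a contraction. Put $Q_j=[j,j+1]\times[0,n]^{k-1}$. Then
\[
Z:=\sum_{z\in\{0,\dots,n-1\}^k}U_zY=\sum_{j=0}^{n-1}\big(P^\chi_{j+1}-P^\chi_j\big)W(\varphi,Q_j).
\]
The terms on the right are orthogonal, so $\|Z\|_2\le n^{k/2}\sigma(\varphi)$. For some $C$ independent of $n$,
\[
n^k(\Theta\varphi,\psi)=\langle Z,W(\psi,[-C,n+C]^k)\rangle\le n^{k/2}(n+2C)^{k/2}\sigma(\varphi)\sigma(\psi).
\]
Letting $n\to\infty$ proves the claim. An idempotent contraction is an orthogonal projection, so $\Theta=1-\Pi_\chi$.

Now let $\varphi\in\Sp_\xi$ with $\xi\in I$. Choose $p$ such that $\chi(p)\le0$ and $\xi(p)<\min_Q\xi$. Then $P^I_pW(\varphi,Q)=0$, and Lemma~\ref{cones}(ii) gives $P^I_pY=0$. By Proposition~\ref{pro1}, $\Theta\varphi\in\Sp_I$. So the self-adjoint operator $\Theta$ preserves $\Sp_I$, and therefore commutes with $\Pi_I$.
\cqfd

We can now describe the complement of a martingale subspace. Its sums are measurable with respect to the remote past of the corresponding filtration.

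\begin{proposition}\label{pro2}
Let $\xi\in\Sigma$ and $\varphi\perp\Sp_\xi$. Then $P^\xi_tW(\varphi,h)=W(\varphi,h)$ for all $t$ and $h$.
\end{proposition}

{\em Proof.}
Call a pair $(I,A)$ of disjoint subsets of $\Sigma$ \emph{admissible} if $\xi\in I$, the set $I\cup A$ is saturated, and the elements of $A$ are linearly independent and extreme in $I\cup A$. Then $I\cup A'$ is saturated for every $A'\subset A$. We show, by downward induction on $|A|$, that the conclusion holds for all
\begin{equation}\label{class}
\varphi\in\Sp_I^\perp\cap\bigcap_{\chi\in A}\Sp_\chi .
\end{equation}
The pair $(\{\xi\},\emptyset)$ then gives the proposition.

\smallskip
\emph{The case $|A|=k$.} Consider a parallelepiped $Q=\bigcap_{\chi\in A}\{s_\chi<\chi\le t_\chi\}$. Since $I\cup A$ lies in some $\Sigma_w$, there is $p$ with $\xi(p)\le t$ and $\chi(p)\le s_\chi$ for all $\chi\in A$. Put $Y=(1-P^I_p)W(\varphi,Q)$. Proposition~\ref{pro1} gives $\overline Y\in\Sp_I$, so $(\overline Y,\varphi)=0$.

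For $\chi\in A$, the projection $P^\chi_{t_\chi}-P^\chi_{s_\chi}$ fixes $W(\varphi,Q)$ by (\ref{mart}), and it commutes with $P^I_p$. So it fixes $Y$. By (\ref{mart}) it annihilates $W(\varphi,h)$ if $h$ vanishes on the slab $\{s_\chi<\chi\le t_\chi\}$. Every $h$ that vanishes on $Q$ is a sum of $k$ functions, each vanishing on one of these slabs. Hence $Y\perp W(\varphi,h)$ for all such $h$, and
\[
0=(\overline Y,\varphi)=\langle Y,W(\varphi,Q)\rangle=\|Y\|_2^2 .
\]
Since $\Gamma(I,p)\subset\{\xi\le t\}$, the conclusion holds for $h=1_Q$. These functions span a dense subspace of $L^2(\R^k)$.

\smallskip
\emph{The case $|A|<k$.} Choose $w\ne0$ such that $\chi(w)=0$ for all $\chi\in A$ and $\xi(w)\ge0$. The set $J_0=\{\chi\in I\cup A:\chi(w)\ge0\}$ is saturated and contains $A$ and $\xi$. Let $J=J_0\cup\Sigma_w$. If $J_0\subset\Sigma_v$, then $J\subset\Sigma_{w+\varepsilon v}$ for small $\varepsilon>0$. A nonnegative combination of elements of $J$ is either positive at $w$, or involves only elements of $J_0$. It follows that $J$ is saturated and that the elements of $A$ are extreme in $J$.

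Take a chain $J_j=J_{j-1}\cup\{\xi_j\}$, $1\le j\le m$, from $J_0$ to $J$, and put $I_j=J_j\setminus A$. The sets $I_j$ and $I_j\cup\{\chi\}$, $\chi\in A$, are saturated. We have $\Pi_{I_0}\varphi=\varphi$, and $\Pi_{I_m}=0$ by Lemma~\ref{proj}(i). Hence $\varphi=\sum_j\varphi_j$, where
\[
\varphi_j=(\Pi_{I_{j-1}}-\Pi_{I_j})\varphi=(1-\Pi_{\xi_j})\Pi_{I_{j-1}}\varphi .
\]
By Lemma~\ref{proj}(ii), all the $\Pi_{I_j}$ preserve $\Sp_\chi$ for $\chi\in A$. So $\varphi_j$ satisfies (\ref{class}) for the pair $(I_{j-1},A\cup\{\xi_j\})$. This pair is admissible: $\xi_j$ is extreme in $J_j$ because $J_{j-1}$ is saturated, and it is independent of $A$ because $\xi_j(w)>0$. The induction hypothesis thus applies to each $\varphi_j$.
\cqfd

\begin{proposition}\label{pro3}
Let $\varphi\in\Sp_\chi$ and let $h$ be a weight vanishing on $\{\chi\le t\}$. Then $W(\varphi,h)$ is Gaussian and independent of $\A(\{\chi\le t\})$.
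\end{proposition}

{\em Proof.}
For $n\ge1$ put $h_j=h1_{\{j/n<\chi-t\le(j+1)/n\}}$ and $Z_j=W(\varphi,h_j)$. We claim that for every $\varphi\in\V$, as $n\to\infty$,
\begin{equation}\label{qv}
\max_j|Z_j|\to0\ \mbox{ in }L^2,\qquad\sum_jZ_j^2\to\sigma^2(\varphi)\int h^2\ \mbox{ in }L^1 .
\end{equation}
By (\ref{iso}), $\esp\sum_jZ_j^2=\sigma^2(\varphi)\int h^2$ for all $n$. So (\ref{qv}) is preserved under limits in $\V$, and we may assume $\varphi\in\Hol$. Then (\ref{mom}) gives $\sum_j\esp Z_j^4=O(1/n)$, which proves the first assertion.

For the second, fix $m$ and let $n\ge m$. Cut $\R^k$ into cubes $Q$ of side $1/m$, and put $Z_{j,Q}=W(\varphi,h_j1_Q)$. Then $\sum_jZ_j^2$ is the sum, over all pairs of cubes, of $X_{Q,Q'}=\sum_jZ_{j,Q}Z_{j,Q'}$. Call two cubes \emph{far} if their centers are at distance at least $C_0\sqrt k/m$. For far cubes, (\ref{ind}) and (\ref{iso}) give
\[
\esp X_{Q,Q'}^2=\sum_j\esp Z_{j,Q}^2\;\esp Z_{j,Q'}^2=O(1/n).
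\]
Let $X_Q$ be the sum of $X_{Q,Q'}$ over the boundedly many $Q'$ that are not far from $Q$. At most $Cn/m$ slabs meet $Q$, and $\|Z_{j,Q}\|_4^2\le Cm^{1-k}/n$ by (\ref{mom}). Hence $\|X_Q\|_2\le Cm^{-k}$. By (\ref{ind}), each $X_Q$ is uncorrelated with all but boundedly many of the others. As only $O(m^k)$ cubes contribute, $\Var(\sum_QX_Q)\le Cm^{-k}$. Letting $n\to\infty$ and then $m\to\infty$ proves (\ref{qv}).

Now let $\varphi\in\Sp_\chi$. By (\ref{mart}), the $Z_j$, $j\ge0$, are martingale differences. They remain so after conditioning on an event of $\A(\{\chi\le t\})$ of positive probability, and (\ref{qv}) persists. The theorem of McLeish (1974, Theorem~2.3) says that the row sums of a martingale difference array satisfying (\ref{qv}) converge in law to ${\mathcal N}(0,\sigma^2(\varphi)\int h^2)$. Here every row sum equals $W(\varphi,h)$. So this variable has that normal law conditionally on every such event.
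\cqfd

We can now finish the proof of Theorem~\ref{th:clt}. Take any $w\ne0$ and a chain $I_j=I_{j-1}\cup\{\xi_j\}$, $1\le j\le m$, from $\emptyset$ to $\Sigma_w$. By Lemma~\ref{proj},
\[
\varphi=\sum_{j=1}^m\varphi_j,\qquad\varphi_j=(\Pi_{I_{j-1}}-\Pi_{I_j})\varphi\in\Sp_{\xi_j}\cap\Sp_{I_{j-1}}^\perp .
\]
For $i>j$ we have $\varphi_i\perp\Sp_{\xi_j}$. By Proposition~\ref{pro2}, the variables $W(\varphi_i,h)$, $i>j$, are $\A(\{\xi_j\le t\})$-measurable for every $t$. By Proposition~\ref{pro3}, $W(\varphi_j,h)$ is Gaussian and independent of this family. So $W(\varphi,h)$ is a sum of independent centered Gaussian variables, and (\ref{iso}) gives its variance.
\cqfd

\section{A fourth moment bound for sums over boxes}\label{sec:mb}

We show here that pair correlations control fourth moments. A sum of blocks is dominated either by its largest block or by a product of two distant blocks. This alternative is familiar from the work of Bourgain and Guth (2011) on oscillatory integrals.

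\begin{thm}\label{th:mom}
An exponentially mixing action satisfies (\ref{mom}).
\end{thm}

{\em Proof.}
Let $B$ have sides $s_1,\dots,s_k\ge1$, and put $v(L)=\prod_i\min(L,s_i)$ for $L\ge1$. Let $m(L)$ be the supremum of the left side of (\ref{mom}) over all $|w_a|\le1$ supported in a half-open cube of side $L$ parallel to $B$. Such a cube contains at most $Cv(L)$ points of $B\cap\Z^k$.

Let $q\ge2$ be an integer and cut a cube of side $qL$ into $q^k$ cubes of side $L$. The number $n$ of those that meet $B$ satisfies
\[
n\le\prod_i\min(q,2+s_i/L)\le3^kv(qL)/v(L).
\]
Let $Y_1,\dots,Y_n$ be the corresponding sums. After a translation, $Y_i^2$ has H\"older norm at most $e^{CL}$. So there is $C_1$, independent of $q$, such that $|\Cov(Y_i^2,Y_j^2)|\le1$ when the two cubes are at distance at least $C_1L$. For such distant pairs, (\ref{var}) gives $\mu(Y_i^2Y_j^2)\le Cv(L)^2$. Comparing each term with the largest one, we get
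\[
\Big|\sum_iY_i\Big|\le C_2\max_i|Y_i|+n\max_{i,j\ {\rm distant}}|Y_iY_j|^{1/2},
\]
with $C_2$ independent of $q$. Therefore $m(qL)\le C_2n^{1/4}m(L)+C_qv(L)^{1/2}$.

As long as $qL\le\max_is_i$, we have $v(qL)\ge qv(L)$. Then $\tilde m=m/\sqrt v$ satisfies
\[
\tilde m(qL)\le C_23^{k/4}q^{-1/4}\tilde m(L)+C_q .
\]
Fix $q$ so that the coefficient of $\tilde m(L)$ is at most $1/2$. Since $\tilde m(1)\le C$, the numbers $\tilde m(q^j)$ with $q^j\le\max_is_i$ are bounded independently of $B$. For the largest such $j$, at most $(q+1)^k$ cubes of side $q^j$ cover $B$, and $v(q^j)\le|B|$.
\cqfd

{\em Proof of Theorem~\ref{th:ip}.}
Since $S_N$ is linear in $h$, Theorem~\ref{th:clt} gives the convergence of the finite dimensional distributions. By (\ref{mom}), the increment of the process over a rectangle $B$ with corners in $N^{-1}\Z^k$ has fourth moment at most $C|B|^2$. This implies tightness, by Theorem~3 of Bickel and Wichura (1971) and the remark that follows it.
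\cqfd

\section{Large deviations for Lyapunov exponents}\label{sec:ld}

This is the section in which we need $k\ge2$. We give $\R^d$ the maximum norm, and we write $s_1\ge s_2\ge\dots$ for singular values.

\begin{thm}\label{th:ld}
Let $k\ge2$, let the action be exponentially mixing and let $\delta>0$. For $x$ outside a set of negligible measure, there is a linear isomorphism $L:\R^d\to T_xM$ such that the maps
\[
L_a=D_xT^a\circ L\circ\diag\big(e^{-\chi_1(a)},\dots,e^{-\chi_d(a)}\big)
\]
satisfy $\|L_a^{\pm1}\|\le e^{\delta R}$ for all $|a|\le R$.
\end{thm}

We use the avalanche principle of Goldstein and Schlag (2001), in the form given by Schlag (2013, Lemma~1).

\begin{thm*}
Let $A_1,\dots,A_m$ be invertible matrices and $\nu\ge16m^2$. Assume that $s_1(A_i)\ge\nu s_2(A_i)$ for all $i$, and that $\|A_{i+1}\|\|A_i\|<\nu^{1/4}\|A_{i+1}A_i\|$ for $i<m$. Then
\[
\Big|\log\|A_m\cdots A_1\|+\sum_{i=2}^{m-1}\log\|A_i\|-\sum_{i=1}^{m-1}\log\|A_{i+1}A_i\|\Big|\le Cm\nu^{-1/2}.
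\]
\end{thm*}

By commutativity, a deviation along one orbit segment is repeated along parallel segments. It therefore requires two distant deviations at a smaller scale, and probabilities get squared from one scale to the next, as in the multiscale analysis of von Dreifus and Klein (1989).

\begin{lem}\label{sv}
Let $v\in\Z^k\setminus\{0\}$ and let $\gamma_1\ge\dots\ge\gamma_d$ be the Lyapunov exponents of $f=T^v$. For all $\delta>0$ and $p>0$,
\[
\mu\Big(\max_j|\log s_j(Df^n)-n\gamma_j|>6\delta n\Big)=O(n^{-p}).
\]
\end{lem}

{\em Proof of Lemma~\ref{sv}.}
Put $u^j_n=\log\|\wedge^jDf^n\|-n(\gamma_1+\dots+\gamma_j)$, so that $u^0_n=u^d_n=0$. Let $J$ be the set of $j$ with $\gamma_j>\gamma_{j+1}$. We may assume that these gaps exceed $50\delta$. Let $G(n,\beta)$ be the set on which
\[
u^j_n\le\beta n\ \mbox{ for all }j,\qquad u^j_n\ge-\beta n\ \mbox{ and }\ u^j_{2n}-u^j_n\ge-\beta n\ \mbox{ for }j\in J.
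\]
By the multiplicative ergodic theorem, $\mu(G(n,\delta))\to1$.

Suppose that $n$ is large, $\beta\le3\delta$, $m\le n$, and $f^{in}x\in G(n,\beta)$ for $0\le i<m$. For $j\in J$, the ratio $s_1/s_2$ of $\wedge^jDf^n$ equals
\[
\exp\big(n(\gamma_j-\gamma_{j+1})+2u^j_n-u^{j-1}_n-u^{j+1}_n\big).
\]
At the points $f^{in}x$ this is at least $\nu=e^{38\delta n}$. Consecutive matrices satisfy $\|A_{i+1}\|\|A_i\|\le e^{6\delta n}\|A_{i+1}A_i\|$. Subadditivity and the avalanche principle give
\begin{equation}\label{ap}
u^j_{mn}(x)\le\beta mn\ \mbox{ for all }j,\qquad
u^j_{mn}(x)=\sum_{i=0}^{m-1}(u^j_{2n}-u^j_n)(f^{in}x)+O(n)\ \mbox{ for }j\in J.
\end{equation}
If the hypothesis holds for $m=2q$, we can use (\ref{ap}) for $m=q$ and $m=2q$, and obtain $x\in G(qn,\beta+C/q)$.

The functions $u^j_n$ and $u^j_{2n}$ have H\"older norm at most $e^{Cn}$. So there is $\zeta:M\to[0,1]$ with $\|\zeta\|\le e^{Cn}$ that vanishes on $G(n,\beta)$ and equals $1$ outside $G(n,\beta+1/n)$. As $k\ge2$, we can fix $w\in\Z^k$ so far from the line $\R v$ that (\ref{em}) yields
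\begin{equation}\label{sq}
\mu\big(\zeta\circ f^{in}\cdot\zeta\circ f^{i'n}T^{nw}\big)\le\mu(\zeta)^2+e^{-n}\qquad\mbox{for all }i,i'.
\end{equation}
Since $T^{nw}$ commutes with $f$, we have $|u^j_m\circ T^{nw}-u^j_m|\le Cn$ for all $m$. Let $\beta\le2\delta$ and $2q\le n$. Then there is a constant $C_1$ such that, if $x\notin G(qn,\beta+C_1/q)$, \emph{both} sequences $(f^{in}x)_{i<2q}$ and $(f^{in}T^{nw}x)_{i<2q}$ leave $G(n,\beta+1/n)$.

Fix an integer $q_0\ge\max(4,2C_1/\delta)$ and a large $n_0\ge2q_0^2$. Define
\[
q_l=2^lq_0,\qquad n_{l+1}=q_ln_l,\qquad\beta_0=\delta,\qquad\beta_{l+1}=\beta_l+C_1/q_l .
\]
Then $\beta_l\le2\delta$ and $q_lq_{l+1}\le n_l$. By (\ref{sq}), the numbers $p_l=1-\mu(G(n_l,\beta_l))$ satisfy $p_{l+1}\le4q_l^2(p_l^2+e^{-n_l})$. Hence $z_l=20q_l^2(p_l+e^{-n_l/2})$ satisfies $z_{l+1}\le z_l^2$. If $n_0$ is large enough, then $z_0\le1/e$, and so $p_l\le\exp(-2^l)$.

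Finally, let $n_{l+1}\le n<n_{l+2}$, and apply (\ref{ap}) with $m=\lfloor n/n_l\rfloor$ blocks of length $n_l$. The exceptional set has measure at most $n\exp(-2^l)$, which is $O(n^{-p})$ because $\log n=O(l^2)$. Outside it, for large $l$, we have $u^j_n\le3\delta n$ for all $j$ and $u^j_n\ge-3\delta n$ for $j\in J$. Between consecutive elements of $J\cup\{0,d\}$ the map $j\mapsto u^j_n$ is concave, so the lower bound holds for all $j$. It remains to note that $\log s_j(Df^n)-n\gamma_j=u^j_n-u^{j-1}_n$.
\cqfd

{\em Proof of Theorem~\ref{th:ld}.}
We write $\lesssim$ and $\approx$ for relations that hold up to factors $e^{C\delta R}$. This suffices because $\delta$ is arbitrary. Choose a long generic $v\in\R^k$ and number the forms so that $\chi_1\ge\dots\ge\chi_d$ on the ball $B(v,2)$. Put $b=\lfloor Rv\rfloor$.

Every $c\in\Z^k$ with $|c|\le2|b|+2R$ is within $\delta R$ of a vector $nv'$, where $v'$ belongs to a finite subset of $\Z^k$ independent of $R$, and $n$ is comparable to $R$. By Lemma~\ref{sv} and a union bound, the following holds for $x$ outside a set of negligible measure. For all such $c$, at all the points $T^ax$ with $|a|\le|b|+2R$, the singular values of $DT^c$ are $\approx$ the numbers $e^{\chi_i(c)}$, arranged in decreasing order.

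Let $e_1,\dots,e_d$ be an orthonormal basis of singular vectors of $DT^{2b}$ at $T^{-b}x$, in decreasing order, and let $F_j$ be the span of $e_j,\dots,e_d$. For $a\in\Z^k$ with $|a|\le R+\sqrt k$, write $DT^{2b}=A'A$ with $A=DT^{b+a}$ and $A'=DT^{b-a}$. By the choice of $v$, we have $s_i(A)\approx e^{\chi_i(b+a)}$ and $s_i(A'A)\approx s_i(A')s_i(A)$. The interlacing inequalities for singular values give
\[
\|A|_{F_j}\|\prod_{i>j}s_i(A)\le|\det A|_{F_j}|
\le\frac{|\det A'A|_{F_j}|}{\prod_{i\ge j}s_i(A')}\approx\prod_{i\ge j}s_i(A).
\]
Thus $|Ae_j|\lesssim e^{\chi_j(b+a)}$. Let $L$ send the $j$-th basis vector of $\R^d$ to $e^{-\chi_j(b)}DT^be_j$. Then $L_a$ sends it to $e^{-\chi_j(b+a)}Ae_j$, so $\|L_a\|\lesssim1$. Since volume is preserved, $\sum_j\chi_j=0$ and $|\det L_a|=1$. Hence $\|L_a^{-1}\|\lesssim1$ as well. Passing to real $a$ costs only a bounded factor.
\cqfd

\section{Averages over Bowen balls}\label{sec:bowen}

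\begin{thm}\label{th:bowen}
If $k\ge2$, an exponentially mixing action has Property~2 of Section~\ref{sec:clt}.
\end{thm}

For one diffeomorphism, a product structure on exponentially small boxes is the basis of the work of Dolgopyat, Kanigowski and Rodriguez Hertz (2024). We obtain such a structure without constructing foliations, by linearizing the action on a Bowen ball. Each Lyapunov coordinate is read at the point of the window where it is most expanded.

Only finitely many windows occur in each argument below, and $\delta>0$ is taken small in terms of them. We call $x$ \emph{good} if there is $L$ as in Theorem~\ref{th:ld} with $\|L_a^{\pm1}\|\le e^{\delta R}$ for all $(a,\rho)$ in the dilates by $R$ of these windows. The other points form a set of negligible measure. Fix a good $x$. For $b=(a,\rho)$ and $y$ near $x$, put
\[
y_b=e^\rho L_a^{-1}\exp_{T^ax}^{-1}(T^ay)\in\R^d .
\]
Given a window $\Delta$, choose points $b_i\in R\Delta$ at which $\lambda_i$ is maximal, and define
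\[
\Psi(y)=\big(y_{b_1}^1,\dots,y_{b_d}^d\big),\qquad
Z_b=\diag\big(e^{\lambda_i(b-b_i)}\big),\qquad
\|u\|_\Delta=\sup_{b=(a,\rho)\in R\Delta}|L_aZ_bu| .
\]
Upper indices denote coordinates. Note that $e^{-\delta R}|u|\le\|u\|_\Delta\le e^{\delta R}|u|$.

\begin{lem}\label{chart}
Let $\rho\ge\tau>0$ on $\Delta$ and $\delta<\alpha\tau/20$. Put $\varepsilon=e^{-\alpha\tau R/4}$ and $U=\{y:d_\Delta(x,y)<e^{\tau R/2}\}$. For large $R$, the following hold.
\begin{enumerate}
\item[(i)] $|y_b-z_b-Z_b(\Psi y-\Psi z)|\le\varepsilon|\Psi y-\Psi z|$ for all $y,z\in U$ and $b\in R\Delta$.
\item[(ii)] $d_\Delta(y,z)=(1+O(\varepsilon))\|\Psi y-\Psi z\|_\Delta$ on $U$, and $\Psi$ is a diffeomorphism from $U$ onto an open set containing $\{u:\|u\|_\Delta\le\frac12e^{\tau R/2}\}$.
\item[(iii)] The Jacobian of $\Psi$ is constant on $U$ up to a factor $1+O(\varepsilon)$.
\end{enumerate}
\end{lem}

{\em Proof of Lemma~\ref{chart}.}
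Put $\varepsilon_1=e^{2\delta R-\alpha\tau R/2}$, so that $R^2e^{2\delta R}\varepsilon_1=o(\varepsilon)$. Let $b,b'\in R\Delta$ with $|b-b'|\le1$. The map $y_b\mapsto y_{b'}$ has derivative $\diag(e^{\lambda_i(b'-b)})$ at $0$. For $y\in U$ we have $\dist(T^ax,T^ay)<e^{-\tau R/2}$, and on the corresponding convex domain the derivative varies by $O(\varepsilon_1)$. So $w_b=y_b-z_b$ satisfies
\[
w^i_{b'}=e^{\lambda_i(b'-b)}w^i_b+O(\varepsilon_1|w_b|).
\]
Go from $b_i$ to $b$ along the segment, which lies in $R\Delta$, in $O(R)$ steps. The form $\lambda_i$ does not increase along it, so errors in the $i$-th coordinate are not amplified. Therefore
\[
|w_b-Z_b(\Psi y-\Psi z)|\le CR\varepsilon_1\sup_{b'\in R\Delta}|w_{b'}| .
\]
This gives first $\sup_b|w_b|\le2|\Psi y-\Psi z|$, and then (i), even with $CR\varepsilon_1$ in place of $\varepsilon$.

Since $e^\rho\dist(T^ay,T^az)=(1+O(e^{-\tau R/2}))|L_aw_b|$, the estimate in (ii) follows. It shows that $\Psi$ is injective and has an invertible derivative. The points of $U$ sent into the stated ball stay in a compact subset of $U$. So $\Psi(U)$ meets that ball in a relatively open and closed set containing $0$, which must be the whole ball.

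For (iii), fix $c\in\Delta$ and let $n=\lceil R\rceil$. Let $\Psi_j$ be the map attached to the window $c+\frac jn(\Delta-c)$, with $\Psi_n=\Psi$. These windows increase with $j$, so all the $\Psi_j$ are defined on $U$. Differentiating the sharper form of (i) for the $(j+1)$-th window gives
\[
D\Psi_j=\big(Y_j+O(R\varepsilon_1)\big)D\Psi_{j+1},
\]
where $Y_j$ is a constant diagonal matrix and $Y_j^{\pm1}=O(1)$. The Jacobian of $\Psi_0(y)=y_{Rc}$ is constant up to a factor $1+O(\varepsilon)$, because the action preserves volume. Multiplying the determinants produces a further error $O(R^2\varepsilon_1)$.
\cqfd

{\em Proof of Theorem~\ref{th:bowen}.}

\emph{Property 2(a).} Let $B_y$ be the unit ball of $d_\Delta$ centered at $y$. Let $x$ be good and $d_\Delta(x,y)<1$. By Lemma~\ref{chart}, $\Psi(B_y)$ lies between two balls of $\|\cdot\|_\Delta$ with center $\Psi y$ and radii $1\pm C\varepsilon$. Hence
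\[
\mu(B_y)=(1+O(\varepsilon))\mu(B_x),\qquad\mu(B_x\triangle B_y)\le C\big(d_\Delta(x,y)+\varepsilon\big)\mu(B_x).
\]
Consider the two probability densities $1_{\{d_\Delta(x,y)<1\}}/\mu(B_x)$ and $1_{\{d_\Delta(x,y)<1\}}/\mu(B_y)$ on $M\times M$. Their ratio is $1+O(\varepsilon)$ outside a set of negligible mass for the first one. So their $L^1$-distance is negligible, which is the first assertion. Next, $|K_\Delta F(x)-K_\Delta F(y)|\le C(d_\Delta(x,y)+\varepsilon)$ for good $x$ and all $y$. The function
\[
y\mapsto\inf_{x\ {\rm good}}\big(K_\Delta F(x)+Cd_\Delta(x,y)\big),
\]
truncated to $[-1,1]$, belongs to $\Lip_R(\Delta^\eta)$ for large $R$. It is within $C\varepsilon$ of $K_\Delta F$ at good points.

\smallskip
\emph{Property 2(b) for nearby windows.} Let $\rho\ge2\tau$ on $\Delta_0\cup\Delta_1$, and let $\kappa=c\tau$, where $c>0$ is a small constant depending only on the action. Assume first that $\Delta_1$ lies in the $\kappa$-neighborhood of $\Delta_0$. No restriction other than (\ref{adm}) is put on $\Delta_2$.

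Choose $0<\eta<\kappa/2$ so that (\ref{adm}) still holds with $\Delta=\Delta_0^{-2\eta}$ in place of $\Delta_0$. Put $r=e^{-\eta R}$ and take $\delta<\eta/4$. Replace $\Delta_1$ and $\Delta_2$ by their convex hulls with $\Delta$, which enlarges the classes of functions. Let $A=\{i:\lambda_i[\Delta_1]>\lambda_i[\Delta]\}$, and let $\pi$ be the projection of $\R^d$ onto the coordinates in $A$. Then $\lambda_i[\Delta_1]=\lambda_i[\Delta]$ for $i\notin A$, and $\lambda_i[\Delta_2]=\lambda_i[\Delta]$ for $i\in A$. At a good point $x$, we can thus choose the points $b_i$ so that the charts of $\Delta,\Delta_1,\Delta_2$ satisfy
\[
(1-\pi)\Psi_1=(1-\pi)\Psi,\qquad\pi\Psi_2=\pi\Psi .
\]
Since $d_{\Delta_1}\le e^{C\kappa R}d_\Delta$ and $c$ is small, the unit ball of $d_\Delta$ at $x$ lies in the domain of $\Psi_1$.

Suppose that $|\Psi y|,|\Psi z|\le\sqrt r$ and $\pi\Psi y=\pi\Psi z$, and put $u=\Psi_1y-\Psi_1z$. For $i\notin A$ we have $|u^i|\le2\sqrt r$. For $i\in A$, apply Lemma~\ref{chart}(i) to $\Delta_1$ at the point $b_i$ chosen for $\Delta$. It gives $|u^i|\le e^{C\kappa R}\varepsilon|u|\le|u|/2$. Hence $|u|\le2\sqrt r$, and $|F(y)-F(z)|\le Ce^{\delta R}\sqrt r$ is negligible. With $f=F\circ\Psi^{-1}$, we have shown that, up to a negligible error,
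\begin{equation}\label{dep}
F(y)=f(\pi\Psi y)\qquad\mbox{whenever }d_\Delta(x,y)\le2r .
\end{equation}

The operator $K_{\Delta_0}$ averages over $d_\Delta$-balls of radius $r^2$. The operator $\tilde K=K_{\Delta_2^\eta}$ averages over $d_{\Delta_2}$-balls of radius $r$, and $d_\Delta\le d_{\Delta_2}$. Let $V$ and $V_2$ be the unit balls of $\|\cdot\|_\Delta$ and $\|\cdot\|_{\Delta_2}$. Let $X$ and $X_2$ be independent and uniformly distributed on $r^2V$ and $rV_2$. By (\ref{dep}) and Lemma~\ref{chart}, up to negligible errors,
\[
\tilde KF(x)=\esp f(\pi X_2),\qquad\tilde KK_{\Delta_0}F(x)=\esp f(\pi(X_2+X)).
\]
As $V\subset e^{2\delta R}V_2$, the laws of $X_2$ and $X_2+X$ differ by $O(e^{2\delta R}r)$ in total variation. So $\tilde K(F-K_{\Delta_0}F)$ is negligible at good points, and hence in $L^1$. Finally, $|\tilde KG-G|\le r$. By 2(a), $\langle F-K_{\Delta_0}F,G\rangle$ is negligible.

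\smallskip
\emph{Property 2(b) in general.} By raising $\Delta_1$ slightly, we may assume that $\lambda_i[\Delta_1]\ne\lambda_i[\Delta_0]$ for all $i$. Keeping $\tau$ fixed, we use induction on an integer $n$ such that the Hausdorff distance between $\Delta_0$ and $\Delta_1$ is at most $n\kappa/2$. The case $n=1$ has just been treated. For $n\ge2$ put
\[
\Delta'=\tfrac{n-1}n\Delta_0+\tfrac1n\Delta_1,\qquad\Delta_2'=\conv(\Delta_2\cup\Delta_0^\eta).
\]
Each $\lambda_i[\Delta']$ lies strictly between $\lambda_i[\Delta_0]$ and $\lambda_i[\Delta_1]$. It follows that, for small $\eta$, both triples $(\Delta',\Delta_1,\Delta_2')$ and $(\Delta_0,(\Delta')^\eta,\Delta_2)$ satisfy (\ref{adm}). We write
\[
\langle F,G-K_{\Delta_0}G\rangle=\langle F-K_{\Delta'}F,\,G-K_{\Delta_0}G\rangle+\langle K_{\Delta'}F,\,G-K_{\Delta_0}G\rangle .
\]
Up to negligible errors, $G$ and $K_{\Delta_0}G$ belong to $\Lip_R(\Delta_2')$, and $K_{\Delta'}F$ belongs to $\Lip_R((\Delta')^\eta)$. The first term is therefore negligible by the induction hypothesis for the first triple. The second term is negligible by 2(a) and the case of nearby windows, applied to the second triple. One more use of 2(a) moves $K_{\Delta_0}$ from $G$ to $F$.
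\cqfd

\small
\begin{thebibliography}{99}

\bibitem{BV} B\'enard, T. and Varj\'u, P. P. (2024). Exponential multiple mixing for commuting automorphisms of a nilmanifold. \emph{Ergodic Theory Dynam. Systems} 44. arXiv:2201.02556.

\bibitem{BW} Bickel, P. J. and Wichura, M. J. (1971). Convergence criteria for multiparameter stochastic processes and some applications. \emph{Ann. Math. Statist.} 42.

\bibitem{BEG} Bj\"orklund, M., Einsiedler, M. and Gorodnik, A. (2020). Quantitative multiple mixing. \emph{J. Eur. Math. Soc.} 22.

\bibitem{BG} Bj\"orklund, M. and Gorodnik, A. (2020). Central limit theorems for group actions which are exponentially mixing of all orders. \emph{J. Anal. Math.} 141. arXiv:1706.09167.

\bibitem{BoGu} Bourgain, J. and Guth, L. (2011). Bounds on oscillatory integral operators based on multilinear estimates. \emph{Geom. Funct. Anal.} 21.

\bibitem{CC} Cohen, G. and Conze, J.-P. (2017). CLT for random walks of commuting endomorphisms on compact abelian groups. \emph{J. Theoret. Probab.} 30. arXiv:1411.3540.

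\bibitem{DD} Dehling, H. and Durieu, O. (2011). Empirical processes of multidimensional systems with multiple mixing properties. \emph{Stochastic Process. Appl.} 121.

\bibitem{DKR} Dolgopyat, D., Kanigowski, A. and Rodriguez Hertz, F. (2024). Exponential mixing implies Bernoulli. \emph{Ann. of Math.} 199.

\bibitem{DK} von Dreifus, H. and Klein, A. (1989). A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124.

\bibitem{GoSc} Goldstein, M. and Schlag, W. (2001). H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions. \emph{Ann. of Math.} 154.

\bibitem{Go} Gordin, M. I. (1969). The central limit theorem for stationary processes. \emph{Dokl. Akad. Nauk SSSR} 188.

\bibitem{GS} Gorodnik, A. and Spatzier, R. (2015). Mixing properties of commuting nilmanifold automorphisms. \emph{Acta Math.} 215. arXiv:1211.0987.

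\bibitem{KK} Kalinin, B. and Katok, A. (2001). Invariant measures for actions of higher rank abelian groups. \emph{Proc. Sympos. Pure Math.} 69.

\bibitem{Leo} Leonov, V. P. (1960). On the central limit theorem for ergodic endomorphisms of compact commutative groups. \emph{Dokl. Akad. Nauk SSSR} 135.

\bibitem{Lev} Levin, M. B. (2013). Central limit theorem for $\Z^d_+$-actions by toral endomorphisms. \emph{Electron. J. Probab.} 18.

\bibitem{Lo} Loeb, P. A. (1975). Conversion from nonstandard to standard measure spaces and applications in probability theory. \emph{Trans. Amer. Math. Soc.} 211.

\bibitem{MO} Maldonado, A. and O'Hare, T. A. (2026). Exponentially mixing SRB measures with exponential Pesin tails are exponentially mixing of all orders. arXiv:2612.36292.

\bibitem{Mc} McLeish, D. L. (1974). Dependent central limit theorems and invariance principles. \emph{Ann. Probab.} 2.

\bibitem{Sc} Schlag, W. (2013). Regularity and convergence rates for the Lyapunov exponents of linear cocycles. \emph{J. Mod. Dyn.} 7. arXiv:1211.0648.

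\bibitem{Si} Sinai, Ya. G. (1960). The central limit theorem for geodesic flows on manifolds of constant negative curvature. \emph{Soviet Math. Dokl.} 1.

\bibitem{Vo} Voln\'y, D. (2015). A central limit theorem for fields of martingale differences. \emph{C. R. Math. Acad. Sci. Paris} 353. arXiv:1504.02439.

\end{thebibliography}

\end{document}
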